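\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[margin=1.0in]{geometry}

\newcommand{\R}{\mathbf{R}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title{Neumann heat kernel estimates in convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be the Neumann heat kernel of an arbitrary convex domain in $\R^n$ and let $g$ be the Gauss kernel. We prove that $\log(p/g)$ is comparable to an explicit geometric integral, for all times and all pairs of points, with constants depending only on $n$. This characterizes the convex domains in which two-sided Gaussian bounds hold with the exact exponent. They hold in the ball and in every bounded convex domain with analytic boundary, and they fail in some convex domains of class $C^\infty$.
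\end{abstract}

\maketitle

\section{Introduction}

We study the heat kernel $p_\Omega(t,x,y)$ of the Neumann Laplacian in an open convex set $\Omega\subset\R^n$. It is the transition density of the Brownian motion with generator $\Delta$ reflected at $\partial\Omega$. The set may be unbounded, and no smoothness is assumed. Write
\[
 g_t(z)=(4\pi t)^{-n/2}e^{-|z|^2/4t},\qquad \varphi=g_1 .
\]
For an open convex set $K$ containing the origin put
\begin{equation}\label{eq:beta}
 \beta(K)=n-\frac{\int_K|\zeta|^2\varphi(\zeta)\,d\zeta}{2\int_K\varphi(\zeta)\,d\zeta}.
\end{equation}
This number lies in $[0,n]$. It is small when $K$ resembles, at unit scale, the whole space or a cone with vertex at the origin. Given $x,y\in\Omega$ and $0<s<t$, let
\[
 \gamma_s=x+\frac st(y-x),\qquad \sigma_s=\sqrt{\frac{s(t-s)}{t}},\qquad
 \B_\Omega(t,x,y)=\int_0^t\beta\Big(\frac{\Omega-\gamma_s}{\sigma_s}\Big)\frac{ds}{\sigma_s^2}.
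\]
Thus $\B_\Omega$ inspects the domain along the segment $[x,y]$, at the scale of the fluctuations of a Brownian bridge. Our main result is the following.

\begin{theorem}\label{thm:main}
For every open convex set $\Omega\subset\R^n$ we have
\begin{equation}\label{eq:main}
 \log\frac{p_\Omega(t,x,y)}{g_t(x-y)}\stackrel{n}{\approx}\B_\Omega(t,x,y),\qquad x,y\in\Omega,\quad t>0 .
\end{equation}
\end{theorem}

The symbol $\stackrel{n}{\approx}$ says that each side is at most a constant multiple of the other, the constant depending only on $n$. The symbols $\stackrel{\Omega}{\approx}$ and $\lesssim$ are used in the same way. There is no additive constant in \eqref{eq:main}. When $\B_\Omega\le1$, the theorem therefore determines the remainder $p_\Omega-g$, and not only $p_\Omega$, up to a constant factor. When $\B_\Omega$ is large, it determines the ratio $p_\Omega/g$ only up to a power.

Most two-sided heat kernel bounds have different constants in the two exponential terms, and so lose all precision for $|x-y|^2\gg t$. Ma{\l}ecki, Serafin and \.Z\'orawik \cite{MSZ} removed this loss for the Fourier--Bessel kernel, and pointed out that it persisted even for the Laplacian in smooth domains of $\R^n$. For the Dirichlet condition, the exact exponent was then obtained in the ball \cite{MS} and in convex $C^{1,1}$ domains \cite{Serafin}, with matching bounds for a subclass of the latter. For reflecting boundaries, such results are known for the Fourier--Dini kernel \cite{LN}, and for the Jacobi kernel and operators that reduce to it \cite{NSS1,NSS2}.

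Less is known about the Neumann Laplacian in a convex domain. The Harnack inequality of Li and Yau \cite{LY} gives $p_\Omega\ge g$ (compare \cite{CY}), and the same paper gives an upper bound with $4+\varepsilon$ in place of $4$. In a bounded domain and for $t\le1$, the method of Sikora \cite{Sikora,CS} gives $p_\Omega\lesssim(1+|x-y|^2/t)^{(n-1)/2}g$. Upper bounds for the remainder are in \cite{LS}, and Frank and Larson \cite{FL} have recently obtained an expansion on the diagonal that is uniform over convex sets. These results do not decide whether
\begin{equation}\label{eq:G}
 p_\Omega(t,x,y)\stackrel{\Omega}{\approx}t^{-n/2}\exp\Big(-\frac{|x-y|^2}{4t}\Big),\qquad x,y\in\Omega,\quad 0<t\le1 .
\end{equation}
We know of no earlier proof of \eqref{eq:G} even for the ball.

Theorem \ref{thm:main} settles this question for all bounded convex domains. Let $\nu$ be the outer unit normal, which exists almost everywhere, and put
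\[
 r_\Omega(t,x,y)=\int_0^t\!\!\int_{\partial\Omega}g_s(z-x)\,g_{t-s}(z-y)\,\frac{(z-\gamma_s)\cdot\nu(z)}{\sigma_s^2}\,dS(z)\,ds .
\]
This integral accounts for a single contact with the boundary.

\begin{corollary}\label{cor:iff}
Let $\Omega$ be bounded and convex. The following conditions are equivalent:
\begin{enumerate}
\item[(i)] the estimate \eqref{eq:G} holds;
\item[(ii)] $\B_\Omega$ is bounded on $(0,1]\times\Omega\times\Omega$;
\item[(iii)] $r_\Omega(t,x,y)/g_t(x-y)$ is bounded on $(0,1]\times\Omega\times\Omega$.
\end{enumerate}
If they hold, then $p_\Omega(t,x,y)-g_t(x-y)\stackrel{\Omega}{\approx}r_\Omega(t,x,y)$ on the same set.
\end{corollary}

Condition (iii) resembles the criterion of Bogdan, Dziuba\'nski and Szczypkowski \cite{BDS} for Schr\"odinger operators with killing potentials. Here, however, the perturbation increases the kernel, and no smallness is required of it.

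In a smooth domain the criterion involves only the function $\delta(z)=\operatorname{dist}(z,\partial\Omega)$ along chords. Let $\Psi(c)=(4\pi)^{-1/2}c\,e^{-c^2/4}$ and
\[
 \D_\Omega(t,x,y)=\int_0^1\Psi\bigg(\frac{\delta(x+u(y-x))}{\sqrt{tu(1-u)}}\bigg)\frac{du}{u(1-u)} .
\]
A bounded convex $C^\infty$ domain is of \emph{finite type} if no line has contact of infinite order with its boundary. Every bounded convex domain with real-analytic boundary is of finite type.

\begin{theorem}\label{thm:good}
\begin{enumerate}
\item[(a)] A bounded convex $C^{1,1}$ domain satisfies \eqref{eq:G} if and only if $\D_\Omega$ is bounded on $(0,1]\times\Omega\times\Omega$.
\item[(b)] The estimate \eqref{eq:G} holds in every convex domain of finite type, in particular in the ball. It also holds in every bounded intersection of finitely many such domains and half-spaces.
\end{enumerate}
\end{theorem}

One might expect \eqref{eq:G} in all smooth convex domains, and bounds with equal exponents are quoted for convex domains in \cite[Section 7.2]{LL}. The next result shows that convexity and smoothness do not suffice, and it gives the order of the worst loss.

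\begin{theorem}\label{thm:bad}
Let $n\ge2$. There are constants $c_n,C_n>0$ such that the following holds for every integer $m\ge2$.
\begin{enumerate}
\item[(a)] In every bounded convex $C^m$ domain, $p_\Omega(t,x,y)\le C(\Omega,m)\,t^{-C_n/m}g_t(x-y)$ for $t\le1$.
\item[(b)] In some bounded convex $C^m$ domain, $p_\Omega(t_k,x_k,y_k)\ge t_k^{-c_n/m}g_{t_k}(x_k-y_k)$ for a sequence $(t_k,x_k,y_k)$ with $t_k\to0$.
\end{enumerate}
Moreover, \eqref{eq:G} fails in some bounded convex $C^\infty$ domain.
\end{theorem}

In these examples the boundary recedes from a chord like a square root over many scales. The critical role of square-root boundaries for Brownian motion goes back to Breiman \cite{Breiman}.

The examples also bear on a question of Chavel \cite{Chavel}, who asked whether $p_{\Omega'}\ge p_\Omega$ for convex domains $\Omega'\subset\Omega$. This is true when a suitable ball separates the two boundaries \cite{Kendall}, and Bass and Burdzy \cite{BB} showed that it is false in general. No multiplicative constant repairs it.

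\begin{corollary}\label{cor:chavel}
There are a bounded convex $C^\infty$ domain $\Omega\subset\R^2$, equilateral triangles $T_k\subset\Omega$, points $x_k,y_k\in T_k$ and times $t_k>0$ such that $p_\Omega(t_k,x_k,y_k)/p_{T_k}(t_k,x_k,y_k)\to\infty$.
\end{corollary}

Section \ref{sec:prel} contains two lemmas on Gaussian integrals over convex sets, and the standard facts on $p_\Omega$ that we need. Theorem \ref{thm:main} is proved in Section \ref{sec:main}, with the lower bound in Proposition \ref{prop:below} and the upper bound in Proposition \ref{prop:above}. The first rests on an $L^1$ monotonicity formula of the kind used in \cite{CY}. The second rests on a weighted $L^2$ identity in the manner of Davies \cite{Davies} and Grigor'yan \cite{Grigoryan}. The Li--Yau inequality, which in the frame of the bridge does not involve the speed $|x-y|/t$, links the two. The remaining results are proved in Section \ref{sec:rest}.

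\section{Preliminaries}\label{sec:prel}

In this section and the next, constants depend only on $n$ unless we say otherwise.

\subsection{Gaussian integrals over convex sets}
Let $K$ be an open convex set containing $0$, with radial function $\varrho(\omega)=\sup\{r:r\omega\in K\}$, $\omega\in S^{n-1}$. We write $\varphi(r)$ for the value of $\varphi$ on $|\zeta|=r$, and set
\[
 \theta(K)=\int_K\varphi\,d\zeta,\qquad
 \beta_0(K)=\theta(K)\beta(K)=\int_K\Big(n-\frac{|\zeta|^2}{2}\Big)\varphi\,d\zeta .
\]
For $F\ge0$ we have the polar formula
\begin{equation}\label{eq:polar}
 \int_{\partial K}F(\zeta)\,(\zeta\cdot\nu)\,dS=\int_{\{\varrho<\infty\}}F(\varrho\,\omega)\,\varrho^n\,d\omega .
\end{equation}
Since $(r^n\varphi(r))'=(n-r^2/2)\,r^{n-1}\varphi(r)$, it follows that
\begin{equation}\label{eq:beta0}
 \beta_0(K)=\int_{\{\varrho<\infty\}}\varrho^n\varphi(\varrho)\,d\omega=\int_{\partial K}(\zeta\cdot\nu)\,\varphi\,dS .
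\end{equation}
In particular $0\le\beta(K)\le n$. Let $B_1$ be the unit ball.

\begin{lemma}\label{lem:tail}
We have $\theta(K)\approx\theta(K\cap B_1)$ and
$\int_{\partial K}(2+|\zeta|^2)(\zeta\cdot\nu)\,\varphi\,dS\lesssim\theta(K)$.
\end{lemma}

\begin{proof}
Note that $\int_0^\varrho r^{n-1}\varphi(r)\,dr\approx(\varrho\wedge1)^n$ and $(2+\varrho^2)\varrho^n\varphi(\varrho)\lesssim(\varrho\wedge1)^n$. Integrate over $\omega$ and use \eqref{eq:polar}.
\end{proof}

The next lemma is a trace inequality. It matters that its right-hand side involves $h$ only on a fixed ball.

\begin{lemma}\label{lem:trace}
Let $K$ be bounded, let $h\in C^1(\overline K)$, and let $H$ be the maximum of $|h|$ on $\overline K\cap\{|\zeta|^2\le6n\}$. Then
\[
 \frac14\int_{\partial K}h^2\,(\zeta\cdot\nu)\,\varphi\,dS-\int_K|\nabla h|^2\varphi\,d\zeta\le\beta_0(K)\,H^2 .
\]
\end{lemma}

\begin{proof}
Fix $\omega$, write $h(r)$ for $h(r\omega)$, and put $E=\int_0^\varrho h'(r)^2r^{n-1}\varphi(r)\,dr$. By \eqref{eq:polar} and \eqref{eq:beta0} it suffices to prove
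\begin{equation}\label{eq:ray}
 \tfrac14\varrho^n\varphi(\varrho)\,h(\varrho)^2\le\varrho^n\varphi(\varrho)\,H^2+E .
\end{equation}
This is clear if $\varrho\le r_0=\sqrt{6n}$. For $r\ge r_0$ we have
\[
 \frac{d}{dr}\,\frac{1}{r^n\varphi(r)}=\Big(\frac12-\frac n{r^2}\Big)\frac{1}{r^{n-1}\varphi(r)}\ge\frac{1}{3r^{n-1}\varphi(r)} .
\]
If $\varrho>r_0$, the Cauchy--Schwarz inequality therefore gives $(h(\varrho)-h(r_0))^2\le3E/(\varrho^n\varphi(\varrho))$. Now \eqref{eq:ray} follows from $h(\varrho)^2\le4h(r_0)^2+\frac43(h(\varrho)-h(r_0))^2$.
\end{proof}

\subsection{The Neumann heat kernel}
The Neumann Laplacian is the operator of the form $\int_\Omega|\nabla u|^2$ on $H^1(\Omega)$. Let $\Omega$ be bounded, convex and of class $C^\infty$, fix $x\in\Omega$, and put $u(s,z)=p_\Omega(s,x,z)$. This function is smooth and positive on $(0,\infty)\times\overline\Omega$. The Harnack inequality of Li and Yau \cite{LY} states that
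\begin{equation}\label{eq:LY}
 s^{n/2}u(s,z)\le(s')^{n/2}u(s',z')\exp\frac{|z-z'|^2}{4(s'-s)},\qquad 0<s<s',\quad z,z'\in\overline\Omega .
\end{equation}
Two further standard facts \cite{LY,Davies,LS} will be used only to compute limits:
\begin{gather}
 u(s,z)\le C(\Omega)\,s^{-n/2}e^{-|z-x|^2/5s},\qquad s\le1,\label{eq:rough}\\
 u(s,z)-g_s(z-x)\to0\quad\text{as }s\to0,\text{ uniformly for $z$ near $x$}.\label{eq:kac}
\end{gather}

\begin{lemma}\label{lem:approx}
Let $\Omega$ be the union of an increasing sequence of bounded convex $C^\infty$ domains $\Omega_j$. Then $p_{\Omega_j}\to p_\Omega$ and $\B_{\Omega_j}\to\B_\Omega$ pointwise on $(0,\infty)\times\Omega\times\Omega$.
\end{lemma}

\begin{proof}
Let $f\in C_c^\infty(\Omega)$ and $\lambda>0$, and let $v_j$ solve the Neumann problem $(\lambda-\Delta)v_j=f$ in $\Omega_j$. The norms $\|v_j\|_{H^1(\Omega_j)}$ are bounded. After extension by zero, any weak limit point of $(v_j,\nabla v_j)$ in $L^2(\Omega)$ has the form $(v,\nabla v)$ with $v\in H^1(\Omega)$. Testing the equations with restrictions of functions from $H^1(\Omega)$ shows that $v$ solves the Neumann problem in $\Omega$. Thus the resolvents converge weakly.

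By \eqref{eq:LY} and $\int_{\Omega_j}p_{\Omega_j}(s,x,z)\,dz=1$, the kernels are locally bounded on $(0,\infty)\times\Omega\times\Omega$, uniformly in $j$. By interior parabolic regularity they are equicontinuous on compact sets. Uniqueness of the Laplace transform identifies each limit point with $p_\Omega$.

The integrands of $\B_{\Omega_j}$ converge by \eqref{eq:beta}. For large $j$ the segment $[x,y]$ has distance at least some $\delta_0>0$ from $\partial\Omega_j$. By \eqref{eq:beta0} the integrands are then at most $C(t,\delta_0)\,\sigma_s^{-2}\exp(-\delta_0^2/8\sigma_s^2)$, and dominated convergence applies.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

Until the last paragraph of this section, $\Omega$ is a bounded convex $C^\infty$ domain. Fix $t>0$ and $x,y\in\Omega$, and write
\[
 R=p_\Omega(t,x,y)/g_t(x-y),\qquad \B=\B_\Omega(t,x,y).
\]
We pass to the variables
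\[
 \tau=\log\frac{s}{t-s}\in\R,\qquad \zeta=\frac{z-\gamma_s}{\sigma_s}\in K_\tau=\frac{\Omega-\gamma_s}{\sigma_s},
\]
in which a Brownian bridge becomes a stationary Ornstein--Uhlenbeck process. We have $d\tau=ds/\sigma_s^2$ and
\begin{equation}\label{eq:bridge}
 \frac{g_s(z-x)\,g_{t-s}(z-y)}{g_t(x-y)}=\sigma_s^{-n}\varphi(\zeta).
\end{equation}
Put $\theta(\tau)=\theta(K_\tau)$ and $\beta(\tau)=\beta(K_\tau)$, so that $\B=\int_\R\beta(\tau)\,d\tau$. As in the proof of Lemma \ref{lem:approx}, $\B<\infty$. Define
\begin{gather*}
 h(\tau,\zeta)=\frac{p_\Omega(s,x,z)}{g_s(z-x)},\qquad \mu(\tau)=h(\tau,0),\\
 I(\tau)=\int_{K_\tau}h\,\varphi\,d\zeta,\qquad J(\tau)=\int_{K_\tau}h^2\varphi\,d\zeta .
\end{gather*}
Finally, let $X=(z-x)/s$ and $Y=(z-y)/(t-s)$, so that $X+Y=\zeta/\sigma_s$. On $\partial K_\tau$ put $a=\sigma_sX\cdot\nu$ and $b=\sigma_sY\cdot\nu$. Since $\Omega$ is convex and contains $x$ and $y$,
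\begin{equation}\label{eq:ab}
 a\ge0,\qquad b\ge0,\qquad a+b=\zeta\cdot\nu .
\end{equation}

\begin{lemma}\label{lem:ident}
As $\tau\to-\infty$, the functions $\theta,\mu,I,J$ tend to $1$. As $\tau\to+\infty$, they tend to $1,R,R,R^2$ respectively. Moreover,
\begin{align}
 \theta'&=\frac12\int_{\partial K_\tau}(b-a)\,\varphi\,dS,\label{eq:dtheta}\\
 I'&=\frac12\int_{\partial K_\tau}b\,h\,\varphi\,dS,\label{eq:dI}\\
 J'&=\frac12\int_{\partial K_\tau}h^2(\zeta\cdot\nu)\,\varphi\,dS-2\int_{K_\tau}|\nabla h|^2\varphi\,d\zeta,\label{eq:dJ}\\
 J'&\le\frac n2J-\frac18\int_{K_\tau}|\zeta|^2h^2\varphi\,d\zeta .\label{eq:dJ2}
\end{align}
\end{lemma}

\begin{proof}
In both limits $K_\tau$ exhausts $\R^n$. As $s\to t$, the densities \eqref{eq:bridge} concentrate at $y$, while $u(s,z)/g_s(z-x)$ is continuous on $[t/2,t]\times\overline\Omega$. This gives the limits at $+\infty$. As $s\to0$, we have $h(\tau,\zeta)\to1$ for each $\zeta$ by \eqref{eq:kac}. For small $s$ we also have $|z-x|\le\sqrt s\,(|\zeta|+1)$, so \eqref{eq:rough} gives $h\le C(\Omega)e^{(|\zeta|+1)^2/20}$. Dominated convergence gives the limits at $-\infty$.

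We compute the derivatives in the fixed domain $\Omega$. Let $G(s,z)=g_{t-s}(z-y)/g_t(x-y)$, so that $\partial_sG=-\Delta G$ and $\nabla G=-GY/2$. By \eqref{eq:bridge},
\[
 \theta=\int_\Omega g_s(z-x)\,G\,dz,\qquad I=\int_\Omega u\,G\,dz .
\]
Green's formula and $\partial_\nu u=0$ give
\[
 \frac{d\theta}{ds}=\frac12\int_{\partial\Omega}g_s(z-x)\,G\,(Y-X)\cdot\nu\,dS,\qquad
 \frac{dI}{ds}=\frac12\int_{\partial\Omega}u\,G\;Y\cdot\nu\,dS .
\]
In the new variables these are \eqref{eq:dtheta} and \eqref{eq:dI}.

Next, $J=\int_\Omega F^2dz$, where $F=ue^\psi$ and $e^{2\psi}=G/g_s(z-x)$. Explicitly,
\[
 \psi=\frac{|z-x|^2}{8s}-\frac{|z-y|^2}{8(t-s)}+\frac n4\log\frac{s}{t-s}+\text{const}.
\]
Hence
\[
 \partial_s\psi+|\nabla\psi|^2=\frac{n}{4\sigma_s^2}-\frac{|X|^2+|Y|^2}{8}+\frac{|X-Y|^2}{16}
 =\frac1{\sigma_s^2}\Big(\frac n4-\frac{|\zeta|^2}{16}\Big).
\]
Since $\nabla u\cdot\nabla(ue^{2\psi})=|\nabla F|^2-|\nabla\psi|^2F^2$, the Neumann condition yields
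\[
 \frac{dJ}{ds}=-2\int_\Omega|\nabla F|^2dz+2\int_\Omega(\partial_s\psi+|\nabla\psi|^2)F^2dz .
\]
As $F=\sigma_s^{-n/2}h\sqrt\varphi$, this reads
\[
 J'=-2\int_{K_\tau}\Big[|\nabla(h\sqrt\varphi)|^2+\Big(\frac{|\zeta|^2}{16}-\frac n4\Big)h^2\varphi\Big]d\zeta .
\]
Dropping the gradient term gives \eqref{eq:dJ2}. The expression in square brackets equals $|\nabla h|^2\varphi-\frac14\operatorname{div}(\zeta\,h^2\varphi)$, and this gives \eqref{eq:dJ}.
\end{proof}

From \eqref{eq:beta0}, \eqref{eq:ab}, \eqref{eq:dtheta} and \eqref{eq:dJ2} we obtain
\begin{equation}\label{eq:slow}
 |\theta'|\le\frac n2\,\theta,\qquad J'\le\frac n2\,J .
\end{equation}
The second inequality and the next lemma give the Harnack-type control that we need.

\begin{lemma}\label{lem:harnack}
The function $\mu$ is nondecreasing. With $\ell(\zeta)=\log(2+|\zeta|^2)$,
\begin{equation}\label{eq:harnack}
 e^{-1/4}\mu\big(\tau-\ell(\zeta)\big)\le h(\tau,\zeta)\le e^{|\zeta|^2/2}\mu(\tau+1),\qquad\zeta\in\overline{K_\tau}.
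\end{equation}
Moreover,
\begin{equation}\label{eq:Jmu}
 J(\tau)\approx\theta(\tau)\,\mu(\tau+1)^2,\qquad\tau\in\R .
\end{equation}
\end{lemma}

\begin{proof}
Let $(s',z')$ correspond to $(\tau+L,\zeta')$, where $L>0$, and put $X'=(z'-x)/s'$. We have
\[
 \frac{|z-z'|^2}{s'-s}+\frac{|z-x|^2}{s}-\frac{|z'-x|^2}{s'}=\frac{|X-X'|^2}{1/s-1/s'} .
\]
Also $X=(y-x)/t+e^{-\tau/2}\zeta/\sqrt t$ and $1/s=(1+e^{-\tau})/t$. Therefore \eqref{eq:LY} becomes
\[
 h(\tau,\zeta)\le h(\tau+L,\zeta')\exp\frac{|\zeta-e^{-L/2}\zeta'|^2}{4(1-e^{-L})}.
\]
Taking $\zeta=\zeta'=0$ shows that $\mu$ is nondecreasing. The choice $\zeta=0$, $L=\ell(\zeta')$ gives the lower bound in \eqref{eq:harnack}, and the choice $\zeta'=0$, $L=1$ gives the upper bound.

On $B_1$ we have $\ell\le2$. By \eqref{eq:harnack} and Lemma \ref{lem:tail}, $J(\tau+3)\gtrsim\theta(\tau+3)\,\mu(\tau+1)^2$. Together with \eqref{eq:slow}, this proves the lower bound in \eqref{eq:Jmu}.

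For the upper bound, let $P(\tau)=J(\tau)/(\theta(\tau)\mu(\tau+1)^2)$. Suppose first that
\begin{equation}\label{eq:tight}
 \int_{K_{\tau'}}|\zeta|^2h(\tau',\zeta)^2\varphi\,d\zeta\le8n\,J(\tau')
\end{equation}
for some $\tau'\in[\tau-1,\tau]$. Then at least half of $J(\tau')$ comes from $|\zeta|^2\le16n$, and \eqref{eq:harnack} gives $P(\tau')\le2e^{16n}$. By \eqref{eq:slow} and the monotonicity of $\mu$, we get $P(\tau)\le2e^{17n}$.

If \eqref{eq:tight} fails on all of $[\tau-1,\tau]$, then $J'\le-\frac n2J$ there by \eqref{eq:dJ2}. With the first inequality in \eqref{eq:slow}, this gives $P(\tau)\le P(\tau-1)$. In both cases
\[
 P(\tau)\le\max\{2e^{17n},P(\tau-1)\}.
\]
We iterate this and use $P(-\infty)=1$ to conclude that $P\le2e^{17n}$.
\end{proof}

\begin{proposition}\label{prop:below}
We have $\log R\gtrsim\B$.
\end{proposition}

\begin{proof}
Let $\pi_\tau$ be the measure $b\,\varphi\,dS/\theta(\tau)$ on $\partial K_\tau$. By \eqref{eq:beta0}, \eqref{eq:ab} and \eqref{eq:dtheta}, its total mass is $\beta/2+\theta'/\theta$. Since $\theta(\pm\infty)=1$,
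\begin{equation}\label{eq:mass}
 \int_\R\pi_\tau(\partial K_\tau)\,d\tau=\B/2 .
\end{equation}
Since $b\le\zeta\cdot\nu$, Lemma \ref{lem:tail} and Chebyshev's inequality give
\begin{equation}\label{eq:cheb}
 \pi_\tau\{\ell\ge L\}\lesssim e^{-L},\qquad L\in\R .
\end{equation}

Let $M=\log\mu$. This function is continuous and nondecreasing, and it goes from $0$ to $\log R$. By \eqref{eq:Jmu} we have $I\le(\theta J)^{1/2}\lesssim\theta(\tau)\mu(\tau+1)$. Using \eqref{eq:dI}, \eqref{eq:harnack} and the inequality $e^{-v}\ge1-v$, we find $C=C(n)$ such that
\[
 C\,\frac{I'(\tau)}{I(\tau)}\ge\int\frac{\mu(\tau-\ell(\zeta))}{\mu(\tau+1)}\,\pi_\tau(d\zeta)
 \ge\int\Big(1-\int_{\tau-\ell(\zeta)}^{\tau+1}dM(\tau')\Big)\pi_\tau(d\zeta).
\]
Integrate over $\tau$. By \eqref{eq:mass} and Fubini's theorem,
\[
 C\log R\ge\frac\B2-\int_\R\Big(\int_{\tau'-1}^\infty\pi_\tau\{\ell\ge\tau-\tau'\}\,d\tau\Big)dM(\tau').
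\]
By \eqref{eq:cheb} the inner integral is bounded by a constant $C'=C'(n)$. The subtracted term is thus at most $C'\log R$, and so $(C+C')\log R\ge\B/2$.
\end{proof}

\begin{proposition}\label{prop:above}
We have $\log R\lesssim\B$.
\end{proposition}

\begin{proof}
We apply Lemma \ref{lem:trace} to the right-hand side of \eqref{eq:dJ}, and then use \eqref{eq:harnack} and \eqref{eq:Jmu}. This gives
\[
 J'(\tau)\le2e^{6n}\beta(\tau)\,\theta(\tau)\,\mu(\tau+1)^2\lesssim\beta(\tau)\,J(\tau).
\]
Hence $2\log R=\int_\R(J'/J)\,d\tau\lesssim\B$.
\end{proof}

The two propositions prove \eqref{eq:main} for bounded convex $C^\infty$ domains, with constants depending only on $n$. Every open convex set is the union of an increasing sequence of such domains, so Lemma \ref{lem:approx} completes the proof of Theorem \ref{thm:main}. \qed

\section{Proofs of the remaining results}\label{sec:rest}

Constants may now depend on $\Omega$ and $m$, and we assume $t\le1$. We keep the notation $K_\tau$ and put
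\[
 \B^0_\Omega(t,x,y)=\int_\R\beta_0(K_\tau)\,d\tau .
\]
By \eqref{eq:beta0} and \eqref{eq:bridge}, $\B^0_\Omega=r_\Omega(t,x,y)/g_t(x-y)$.

\begin{proof}[Proof of Corollary \ref{cor:iff}]
Let $\Omega$ contain a ball of radius $r_0$ and have diameter $d$. Shrink this ball towards $\gamma_s$ by the factor $\sigma_s/(1+d)$. By convexity, $K_\tau\cap B_1$ contains a ball of radius $r_0/(1+d)$. Hence $\theta(K_\tau)\gtrsim1$ and
\begin{equation}\label{eq:BB0}
 \B^0_\Omega\le\B_\Omega\lesssim\B_\Omega^0 .
\end{equation}
The equivalences now follow from Theorem \ref{thm:main}. So does the last assertion, because $e^v-1\approx v$ for bounded $v\ge0$.
\end{proof}

If $K$ is a half-space whose boundary lies at distance $c$ from the origin, then $\beta_0(K)=\Psi(c)$ by \eqref{eq:beta0}. If $\Omega$ is a half-space, this distance for $K_\tau$ is
\[
 c=\big(e^{-\tau/2}\delta(x)+e^{\tau/2}\delta(y)\big)/\sqrt t .
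\]
The substitution $w=(e^{\tau/2}\delta(y)-e^{-\tau/2}\delta(x))/\sqrt t$, for which $dw=\frac c2\,d\tau$ and $c^2=w^2+4\delta(x)\delta(y)/t$, gives
\begin{equation}\label{eq:half}
 \B^0_\Omega(t,x,y)=2e^{-\delta(x)\delta(y)/t}.
\end{equation}
This agrees with the exact formula $p_\Omega/g=1+e^{-\delta(x)\delta(y)/t}$. Smooth domains are treated by comparison with half-spaces.

\begin{lemma}\label{lem:smooth}
If $\Omega$ is a bounded convex $C^{1,1}$ domain, then $|\B^0_\Omega-\D_\Omega|\lesssim\sqrt t$. Moreover, $\B_\Omega\le4\B_\Omega^0$ for $t\le t_0(\Omega)$.
\end{lemma}

\begin{proof}
Let $r_0$ be a radius for the interior ball condition. Put $c=\delta(\gamma_s)/\sigma_s$ and $\rho=r_0/\sigma_s$. Choose coordinates $\zeta=(\zeta',\zeta_n)$ in which $(0,c)$ is a point of $\partial K_\tau$ nearest to the origin. Then $K_\tau\subset H=\{\zeta_n<c\}$. We claim that
\[
 H\setminus K_\tau\subset\{|\zeta|\ge\rho/2\}\cup\{c-|\zeta'|^2/\rho\le\zeta_n<c\}.
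\]
If $c\ge\rho/2$, this holds because $K_\tau$ contains the ball of radius $c$ about the origin. If $c<\rho/2$, it holds because $K_\tau$ contains the ball of radius $\rho$ about $(0,c-\rho)$.

It follows that $\int_{H\setminus K_\tau}(1+|\zeta|^2)\varphi\,d\zeta\lesssim\sigma_s$. Hence $|\beta_0(K_\tau)-\Psi(c)|\lesssim\sigma_s$ and $\theta(K_\tau)\ge\frac12-C\sigma_s$. To finish, note that $\int_\R\Psi(c)\,d\tau=\D_\Omega$, $\int_\R\sigma_s\,d\tau=\pi\sqrt t$ and $\sigma_s\le\sqrt t$.
\end{proof}

Let $f(u)=\delta(x+u(y-x))$. This function is positive and concave on $[0,1]$. For $0\le u\le u_0\le1/2$ it therefore satisfies
\begin{equation}\label{eq:concave}
 \max\{f(0)/2,\ uf(u_0)/u_0\}\le f(u)\le2f(u_0).
\end{equation}
The next lemma says that $\D_\Omega$ stays bounded if the first inequality can be reversed. Conditions that compare the distances of the endpoints and of the midpoint of a chord to the boundary also appear in the Dirichlet problem \cite{MS,Serafin}.

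\begin{lemma}\label{lem:chord}
Let $0<u_0\le1/2$, and suppose that
\begin{equation}\label{eq:reverse}
 f(u)\le A\big(f(0)+uf(u_0)/u_0+u\sqrt{t/u_0}\,\big),\qquad0\le u\le u_0 .
\end{equation}
Then the part of the integral $\D_\Omega(t,x,y)$ over $(0,u_0)$ is at most $C(A)$.
\end{lemma}

\begin{proof}
Let $c(u)$ be the argument of $\Psi$ in $\D_\Omega$, and put $\tilde c(u)=\max\{f(0),uf(u_0)/u_0\}/\sqrt{tu}$. By \eqref{eq:concave} and \eqref{eq:reverse},
\[
 \tilde c/2\le c\le3A\big(\tilde c+\sqrt{u/u_0}\,\big).
\]
Since $\Psi(c)\le\min\{c,1/c\}$, we get $\Psi(c)\le C(A)\big(\min\{\tilde c,1/\tilde c\}+\sqrt{u/u_0}\,\big)$. At each point, $\tilde c$ equals one of two fixed functions of the form $\mathrm{const}\cdot u^{\pm1/2}$. Hence $\int_0^\infty\min\{\tilde c,1/\tilde c\}\,du/u\le8$. Finally, $\int_0^{u_0}\sqrt{u/u_0}\,du/u=2$.
\end{proof}

Suppose that $\Omega$ is of class $C^m$, $m\ge2$. Choose a defining function $P\in C^m(\R^n)$ with $P\approx\delta$ in $\Omega$, and put $Q(u)=P(x+u(y-x))$. Taylor's formula and the equivalence of norms on polynomials of degree less than $m$ give
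\[
 \max_{[0,u_0]}|Q'|\lesssim u_0^{-1}\max_{[0,u_0]}|Q|+u_0^{m-1}\max_{[0,u_0]}|Q^{(m)}| .
\]
Since $Q\approx f$ and $|Q^{(m)}|\lesssim|x-y|^m$, we deduce from \eqref{eq:concave} that
\begin{equation}\label{eq:markov}
 f(u)\lesssim f(0)+uf(u_0)/u_0+u\,u_0^{m-1}|x-y|^m,\qquad0\le u\le u_0\le1/2 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:good}]
Part (a) follows from Corollary \ref{cor:iff} and Lemma \ref{lem:smooth}.

For (b), let $\Omega$ be of finite type and take $P\in C^\infty$. By compactness there is $k$ such that $\sum_{j=0}^k|\partial_e^jP(z)|\gtrsim1$ for all $z\in\overline\Omega$ and all unit vectors $e$. So the Taylor polynomial of $Q$ of degree $k$ has a coefficient of size $\gtrsim|x-y|^k$, while the remainder is $O(|x-y|^{k+1})$. Hence
\[
 \max_{[0,1]}Q\gtrsim|x-y|^k
\]
when $|x-y|$ is small. For the remaining chords the same bound follows by passing to a subsegment of fixed small length.

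By concavity $\max f\le2f(1/2)$, so $|x-y|^{k+1}\lesssim f(1/2)$. Now \eqref{eq:markov} with $m=k+1$ gives \eqref{eq:reverse} with $u_0=1/2$. Lemma \ref{lem:chord} and the symmetry in $x,y$ show that $\D_\Omega$ is bounded. By Lemma \ref{lem:smooth}, so is $\B_\Omega^0$.

The radial function of $K\cap K'$ is the smaller of the two radial functions. By \eqref{eq:beta0}, $\beta_0(K\cap K')\le\beta_0(K)+\beta_0(K')$. Thus $\B^0$ is subadditive under intersections. By \eqref{eq:half} and the case just treated, it is bounded for every domain in (b), and Corollary \ref{cor:iff} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bad}]
For (a), take $u_0=\frac12t^{1/(2m-1)}$. Then $u_0^{m-1}\le\sqrt{t/u_0}$, so \eqref{eq:markov} implies \eqref{eq:reverse}. On $(u_0,1/2)$ we use $\Psi\le1$. By Lemma \ref{lem:chord} and symmetry,
\[
 \D_\Omega\le C+4\log\frac1{2u_0}\le C+\frac4m\log\frac1t .
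\]
Lemma \ref{lem:smooth} gives $\B_\Omega\le C+\frac{16}m\log\frac1t$ for $t\le t_0$. For $t_0\le t\le1$, $\B_\Omega$ is bounded by \eqref{eq:BB0} and the same lemma. Theorem \ref{thm:main} now gives (a).

We turn to the examples. Fix a smooth function $\chi\colon\R\to[0,1]$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For $k\ge4$ let
\[
 \psi_k(r)=\varepsilon_k\,r^{-3/2}\chi(4^kr)\big(1-\chi(2^{k+1}r)\big).
\]
Here $\varepsilon_k=4^{-km}$ for (b), and $\varepsilon_k=4^{-k^2}$ for the $C^\infty$ example. The function $\psi_k$ is supported in $[4^{-k},2^{-k}]$ and equals $\varepsilon_kr^{-3/2}$ on $[2\cdot4^{-k},2^{-k-1}]$. Also $\|\psi_k\|_{C^j}\le C_j\varepsilon_k4^{k(j+3/2)}$.

Define $\Phi$ by
\[
 \Phi(0)=\Phi'(0)=0,\qquad\Phi''(r)=\sum_{k\ge4}\psi_k(r-2^{-k}).
\]
Then $\Phi$ is nonnegative, convex and $1$-Lipschitz, and it is of class $C^m$ or $C^\infty$ respectively. Let $\Lambda$ be a smooth convex nondecreasing function that vanishes exactly on $(-\infty,1]$, and put
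\[
 \Omega=\{z\in\R^n:\ z_n>\Phi(z_1)+\Lambda(|z|^2)\}.
\]
This is a bounded convex domain with the smoothness of $\Phi$. In the unit ball it coincides with $\{z_n>\Phi(z_1)\}$.

Let $k$ be large and $l=2^{-k}$. In the $(z_1,z_n)$-plane consider the points
\[
 \bar x_k=(l,\Phi(l)),\qquad\bar y_k=\bar x_k+l\,(1,\Phi'(2l)).
\]
The point $\bar x_k+u(\bar y_k-\bar x_k)$ lies above the graph of $\Phi$ at the height
\[
 v(u)=\int_0^l\min\{ul,r\}\,\psi_k(r)\,dr .
\]
For $2^{2-k}\le u\le1/2$ we have
\[
 \tfrac12\varepsilon_k\sqrt{ul}\le v(u)\le4\varepsilon_k\sqrt{ul}.
\]
The upper bound follows from $\psi_k\le\varepsilon_kr^{-3/2}$, and the lower bound from integrating over $[ul/2,ul]$ only. The distance from this point to $\partial\Omega$ lies between $v(u)/\sqrt2$ and $v(u)$.

Put $t_k=\varepsilon_k^2l$, and take any $x_k,y_k\in\Omega$ sufficiently close to $\bar x_k,\bar y_k$. For $2^{2-k}\le u\le1/2$, the argument of $\Psi$ in $\D_\Omega(t_k,x_k,y_k)$ then lies between two positive absolute constants. Hence $\D_\Omega(t_k,x_k,y_k)\ge ck$ with an absolute constant $c>0$. By Lemma \ref{lem:smooth}, \eqref{eq:BB0} and Theorem \ref{thm:main}, there is $c'>0$ depending only on $n$ such that, for large $k$,
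\begin{equation}\label{eq:blowup}
 p_\Omega(t_k,x_k,y_k)\ge e^{c'k}g_{t_k}(x_k-y_k).
\end{equation}
This disproves \eqref{eq:G} in the $C^\infty$ example. In the $C^m$ example $t_k=2^{-k(4m+1)}$, and (b) follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:chavel}]
Take the $C^\infty$ example above with $n=2$. Let $T_k$ be the open equilateral triangle erected upwards on the segment $[\bar x_k,\bar y_k]$. The segment lies in $\overline\Omega$ and its slope tends to zero, so $T_k\subset\Omega$ for large $k$. We may choose the points $x_k,y_k$ in $T_k$.

The side of $T_k$ is at least $2^{-k}\ge\sqrt{t_k}$. By scaling and Theorem \ref{thm:good}(b) for the unit triangle, $p_{T_k}(t_k,x_k,y_k)\le Cg_{t_k}(x_k-y_k)$ with an absolute constant $C$. Comparison with \eqref{eq:blowup} completes the proof.
\end{proof}

\end{document}
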